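\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\shHom}{\mathcal{H}\!\mathit{om}}
\DeclareMathOperator{\shTor}{\mathcal{T}\!\mathit{or}}
\DeclareMathOperator{\rQgr}{Qgr-\!}
\DeclareMathOperator{\rqgr}{qgr-\!}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\mf}{\mathfrak}
\newcommand{\sA}{\mathcal A}
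\newcommand{\sC}{\mathcal C}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sR}{\mathcal R}
\newcommand{\sT}{\mathcal T}
\newcommand{\sV}{\mathcal V}
\newcommand{\ver}[1]{^{(#1)}}

\title{Noetherian geometric algebras in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sigma$ be an automorphism of a projective variety $X_0$, and let $R$ be any noetherian connected graded subalgebra of $\kk(X_0)[z;\sigma]$. We show that a Veronese subring of $R$ is the section ring of an ample noetherian bimodule algebra on a projective variety $X$. If $R$ is generated in degree 1, then in large degree it is a na\"ive blowup of $X$. This answers a question of Rogalski and Stafford.

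We deduce that $R$ has cohomological dimension $\dim X$, which settles a question of Stafford and Van den Bergh for these rings and proves a conjecture of Sierra. We also show that finitely generated $R$-modules have rational Hilbert series, and that $R$ satisfies $\chi$ only when a Veronese subring is a twisted homogeneous coordinate ring.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{INTRO}

Noetherian subalgebras of twisted homogeneous coordinate rings include the na\"ive blowups of \cite{KRS,RS-0}, the geometric idealizers of \cite{S-idealizer}, and the ADC rings of \cite{S-surfprop}. Each of these is built as the ring of sections of a sheaf of algebras, and is studied through that sheaf. On curves and surfaces, classification theorems show that essentially every noetherian subalgebra arises in this way. In this paper we prove that the same is true in every dimension, and we determine the basic homological and numerical invariants of all these rings.

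We work over an algebraically closed field $\kk$, of any characteristic and cardinality. Noetherian rings are noetherian on both sides. If $\sigma$ is an automorphism of a variety, we write $f^\sigma:=f\circ\sigma$ and $\sF^\sigma:=\sigma^*\sF$.

\begin{defn}\label{def-geometric}
A {\em noetherian geometric algebra} is a noetherian connected graded subalgebra $R\neq\kk$ of $\kk(X_0)[z;\sigma]$, where $X_0$ is a projective variety and $\sigma\in\Aut(X_0)$. Its {\em function field} is the degree 0 part of its graded quotient ring.
\end{defn}

We do not assume that $R$ is generated in degree 1, or that its function field is all of $\kk(X_0)$. Our main result is the following.

\begin{theorem}\label{ithm-main}
Let $R$ be a noetherian geometric algebra with function field $K$. Then there are
\begin{itemize}
\item an integer $e\geq 1$, and a projective variety $X$ with $\kk(X)=K$ on which $\tau:=\sigma^e$ induces an automorphism;
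\item a $\tau$-ample invertible sheaf $\sL$ on $X$; and
\item ideal sheaves $\sI_n$ on $X$, with $\sI_0=\sO_X$ and $\sI_n\sI_p^{\tau^n}\subseteq\sI_{n+p}$,
\end{itemize}
so that the sheaves $\sR_n:=\sI_n\otimes\sL\otimes\sL^\tau\otimes\cdots\otimes\sL^{\tau^{n-1}}$ have these properties.

$(1)$ The Veronese ring $R\ver{e}$ is a subalgebra of finite codimension in the section ring $\bigoplus_{n\geq0}H^0(X,\sR_n)$.

$(2)$ The bimodule algebra $\sR:=\bigoplus(\sR_n)_{\tau^n}$ is noetherian, and the sequence $\{(\sR_n)_{\tau^n}\}$ is left and right ample.

$(3)$ For $n\gg0$ the stalks of $\sI_n$ have finite projective dimension. For each $n$ and each $x\in X$, the point $\tau^t(x)$ lies in the cosupport of $\sI_n$ for only finitely many $t\in\ZZ$.

If $R$ is generated in degree 1, we may take $e=1$, and then $\sI_n=\sI\sI^\sigma\cdots\sI^{\sigma^{n-1}}$, where $\sI$ defines a (possibly empty) subscheme of codimension at least 2. That is, in large degree $R$ is a twisted homogeneous coordinate ring or a na\"ive blowup.
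\end{theorem}

By a theorem of Van den Bergh, recalled as Theorem~\ref{thm-VdB} below, any bimodule algebra satisfying $(2)$ has a noetherian section ring. Theorem~\ref{ithm-main} is the converse: up to Veronese subrings, his construction gives all noetherian geometric algebras.

For curves, Theorem~\ref{ithm-main} follows from the work of Artin and Stafford \cite{AS}. For surfaces it is due to Rogalski and Stafford \cite{RS} when $R$ is generated in degree 1, and to Sierra \cite{S-surfclass,S-surfprop} when $R$ has GK-dimension 3 and $\kk$ is uncountable. Rogalski and Stafford asked in \cite[Section~1.5]{RS} whether their theorem has a version in arbitrary dimension. The results available in higher dimension assume generation in degree 1, together with a further hypothesis. Rogalski and Zhang \cite{RZ} assume that $R$ is strongly noetherian. Nevins and Sierra \cite{NS} assume that the tails of point modules are corepresented by a projective variety, and that only points of this variety are blown up.

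The {\em right cohomological dimension} of a connected graded algebra $R$ is the cohomological dimension of the functor $\Hom_{\rQgr R}(R,-)$. Stafford and Van den Bergh asked \cite[p.~194]{SV} whether it is finite whenever $R$ is noetherian. Finiteness was proved for the three families above in the papers cited. It fails for some subalgebras of twisted homogeneous coordinate rings that are only right noetherian \cite[Example~9.7]{S-idealizer}. Sierra conjectured in \cite[Section~6]{S-surfprop} that the exact value for a noetherian ADC ring is 2. The next theorem includes this conjecture.

\begin{theorem}\label{ithm-props}
Let $R$ be a noetherian geometric algebra whose function field has transcendence degree $d$.

$(1)$ The left and right cohomological dimensions of $R$ are both equal to $d$.

$(2)$ $R$ satisfies right $\chi$ if and only if it satisfies left $\chi$, if and only if some Veronese subring of $R$ is a twisted homogeneous coordinate ring $B(X,\sL,\tau)$ with $\sL$ $\tau$-ample.

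$(3)$ Every finitely generated graded $R$-module has a rational Hilbert series.
\end{theorem}

\begin{corollary}\label{icor-scheme}
Let $R$ be a noetherian connected graded subalgebra of a twisted homogeneous coordinate ring of an arbitrary projective scheme $X_0$. Then $R$ has left and right cohomological dimension at most $\dim X_0$, and all finitely generated graded $R$-modules have rational Hilbert series.
\end{corollary}

We note two limits on these results. We need $\sigma$ to be an automorphism of some projective variety, so the birationally commutative algebras of GK-dimension 4 found in \cite{RSi} are not covered. Also, when $R$ is not generated in degree 1, we do not put the $\sI_n$ into an explicit form like the ADC data of \cite{S-surfprop}.

The paper is organized as follows. Section~\ref{BACKGROUND} fixes notation. In Section~\ref{VALUATIONS} we show that along any valuation a fixed Veronese subring of $R$ eventually behaves as if it were generated in degree 1. In Section~\ref{MODEL} we construct $X$ as a proper variety, by blowing up $X_0$ once and then contracting. In Section~\ref{PROJECTIVE} we construct $\sL$ and prove that $X$ is projective. Section~\ref{AMPLE} completes the proof of Theorem~\ref{ithm-main}. Sections~\ref{PROJ} and~\ref{HILBERT} prove Theorem~\ref{ithm-props} and Corollary~\ref{icor-scheme}.

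\section{Bimodule algebras}\label{BACKGROUND}

Varieties are integral and separated, and their points need not be closed. Modules are graded right modules unless we say otherwise. A point $y$ is {\em periodic} if $\sigma^n(y)=y$ for some $n\geq1$. A set $Z$ is {\em $\sigma$-stable} if $\sigma(Z)=Z$.

\begin{lemma}\label{lem-orbit}
Let $y$ be a point of a variety with automorphism $\sigma$. The closure of $\{\sigma^t(y)\}_{t\geq a}$ is $\sigma$-stable and independent of $a$. For some $q\geq1$, the closure of $\{\sigma^{qt}(y)\}_{t\geq a}$ is irreducible.
\end{lemma}
\begin{proof}
The closures form a descending chain which $\sigma$ shifts by one step. The chain stabilizes, so it is constant. Choose $q$ so that the closure of the $\sigma^q$-orbit is minimal. A component of this closure containing $y$ is stable under a power of $\sigma^q$, and so is the whole closure.
\end{proof}

Let $R$ be a noetherian geometric algebra with function field $K$, of transcendence degree $d$. Every Veronese subring of $R$ is a noetherian geometric algebra with the same function field, and $R$ is finitely generated over it on both sides. We may therefore assume that $R_1\neq0$ and, after rescaling $z$, that $z\in R_1$. For integers $a\leq b$, put
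\[ R_{ab}:=(R_{b-a}z^{a-b})^{\sigma^a}\subseteq K.\]
Then $1\in R_{ab}$ and $R_{ab}R_{bc}\subseteq R_{ac}$. An $R$-module is the same thing as a sequence of vector spaces $M_n$ with associative products $M_a\otimes R_{ab}\to M_b$. The free module generated in degree $a$ is $P_a:=\bigoplus_{b\geq a}R_{ab}$. The opposite ring of $R$ is obtained by replacing $\sigma$ by $\sigma^{-1}$ and $R_{ab}$ by $R_{-b,-a}$; this is what we mean by {\em symmetry}.

A {\em model} for $R$ is a proper variety $Y$ with an automorphism $\sigma$ and an equivariant inclusion $K\subseteq\kk(Y)$. Thus $X_0$ is a model. On a model $Y$, let $\sR_{ab}:=R_{ab}\sO_Y\subseteq\kk(Y)$. These sheaves form a graded bimodule algebra $\sR=\bigoplus(\sR_{0n})_{\sigma^n}$ in the sense of \cite{VdB} and \cite[Section~2]{S-surfprop}.

An {\em $\sR$-module} is a sequence of quasicoherent sheaves $\sM_n$ with associative products $\sM_a\otimes\sR_{ab}\to\sM_b$. It is {\em coherent} if the $\sM_n$ are coherent and finitely many of them generate $\sM$. It is {\em bounded} if $\sM_n=0$ for $n\gg0$. We write
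\[ \sP_a:=\bigoplus_{b\geq a}\sR_{ab},\qquad \Gamma(\sM):=\bigoplus_nH^0(Y,\sM_n).\]
The category $\rQgr\sR$ is the quotient of the category of $\sR$-modules by the direct limits of bounded modules, and $\rqgr\sR$ is its subcategory of noetherian objects. We define $\rQgr R$ and $\rqgr R$ in the same way.

We call $\sR$ {\em right noetherian} if submodules of $\sP_0$ are coherent. We call $\sR$, or the sequence $\{(\sR_{0n})_{\sigma^n}\}$, {\em right ample} if, for each coherent sheaf $\sF$ and all $n\gg0$, the sheaf $\sF\otimes\sR_{0n}$ is globally generated and has no higher cohomology. The left-handed notions are symmetric. An invertible sheaf $\sL$ is {\em $\sigma$-ample} if the sheaves $\sL_n:=\sL\otimes\sL^\sigma\otimes\cdots\otimes\sL^{\sigma^{n-1}}$ form a right ample sequence.

\begin{theorem}\label{thm-VdB}
{\em (\cite[Theorem~5.2]{VdB}; see also \cite[Theorem~2.12]{KRS})}
Let $\sR$ be a right noetherian, right ample graded bimodule algebra on a projective scheme. Then its section ring $T$ is right noetherian, and $\Gamma$ induces an equivalence $\rqgr\sR\simeq\rqgr T$. \qed
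\end{theorem}

In the next lemma we regard an $\sR$-module as a family of $R$-modules parameterized by $Y$, as in \cite{AZ2}.

\begin{lemma}\label{lem-coherent}
Let $Y$ be a model and let $\sM$ be a coherent $\sR$-module.

$(1)$ Every submodule of $\sM$ is coherent; in particular, $\sR$ is noetherian. If $\sF$ is a coherent sheaf, the $\sR$-modules $\bigoplus_n\shTor_i^Y(\sF,\sM_n)$ are coherent.

$(2)$ $\sM$ has a finite filtration in which each factor consists of torsion-free sheaves on a single subvariety of $Y$. In particular, the $\sM_n$ have only finitely many associated points in all.

$(3)$ The set $\bigcup_{n\geq a}\Supp\sM_n$ is closed, and is independent of $a\gg0$. We denote it by $\Supp\sM$.

$(4)$ Suppose that $Y$ is projective, with ample invertible sheaf $\sA$. Then $\Gamma(\sM)$ is a finitely generated $R$-module. For each $l$ there is $j_0$ so that every $\sM_n$ has a partial resolution $\sQ_l\to\cdots\to\sQ_0\to\sM_n\to0$ by finite sums of the sheaves $\sA^{-j}$, $0\leq j\leq j_0$.
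\end{lemma}
\begin{proof}
$(1)$. On an affine open set $\Spec C$, the module $\sM$ is finitely generated over $C\otimes_\kk R$, which is noetherian by the Hilbert basis theorem. Resolving $\sF$ by finite free $C$-modules exhibits $\shTor_i$ as a subquotient of a finite sum of copies of $\sM$.

$(2)$. Among the associated points of the $\sM_n$, choose one whose closure $Z$ is minimal. The sections killed by $\sI_Z$ form a nonzero submodule of the required kind. Continue in the quotient.

$(3)$. These sets are closed because $\sM_{\geq a}$ is coherent, and they decrease with $a$.

$(4)$. Any locally finitely generated sheaf of graded $\sO_Y\otimes_\kk R$-modules is a quotient of a finite sum of sheaves $\sA^{-j}\otimes_\kk P_a$ with $j\geq0$, and the kernel is again locally finitely generated. Iterating and taking degree $n$ gives the resolutions. The $R$-modules $H^i(Y,\sA^{-j})\otimes P_a$ are finitely generated. By descending induction on $i$, so is $H^i$ of every such sheaf.
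\end{proof}

We also need a form of the Ore condition that survives restriction to subschemes.

\begin{lemma}\label{lem-Ore}
Let $C\neq0$ be a commutative $\kk$-algebra. Suppose given linear maps $\phi:R_{ab}\to C$, for $b\geq a\geq a_0$, that are compatible with products. Suppose that each $\phi(R_{ab})$ contains $1$, and that its nonzero elements are units. Then for $a\gg0$ there is a subfield $F\subseteq C$ such that:

$(1)$ $F$ contains $\phi(R_{bc})$ for all $c\geq b\geq a$;

$(2)$ for each finite-dimensional subspace $H\subseteq F$, there are $b\geq a$ and $0\neq s\in\phi(R_{ab})$ with $sH\subseteq\phi(R_{ab})$.
\end{lemma}
\begin{proof}
The cyclic $R$-modules $N^a:=\bigoplus_b\phi(R_{ab})$ decrease with $a$, and a nonzero element of degree $b$ generates a copy of $N^b$. The noetherian module $N^{a_0}$ has a uniform submodule, so $N^a$ is uniform for $a\gg0$. Let $F$ be the set of $f\in C$ such that $fN\subseteq N^a$ for some nonzero submodule $N\subseteq N^a$. A nonzero $f\in F$ is a ratio of units, and $f^{-1}\in F$. Since any two nonzero submodules of $N^a$ meet, $F$ is closed under sums and products, and $(2)$ holds. For $(1)$, note that $\phi(R_{bc})N^c\subseteq N^a$.
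\end{proof}

\section{Valuations and thin modules}\label{VALUATIONS}

There may be no Veronese subring of $R$ that is generated in degree 1. In this section we find a substitute. Call a finitely generated module $M$ {\em thin} if $\dim_\kk M_n=1$ for all $n\gg0$.

\begin{proposition}\label{prop-thin}
Let $S$ be any noetherian connected graded $\kk$-algebra. There is an integer $e\geq1$ such that every thin $S$-module $M$ satisfies $M_aS_e=M_{a+e}$ for $a\gg0$.
\end{proposition}
\begin{proof}
If $e$ works for $M$, so does every multiple of $e$. We prove, for all pairs $(S,I)$ with $I$ a graded ideal of $S$, that a single $e$ works for all thin modules killed by a power of $I$. The proposition is the case $I=0$. We use induction on the graded right Krull dimension of $S/I$.

If $S/I$ is finite-dimensional, there are no such modules. Otherwise, replace $I$ by its prime radical. By the graded Goldie theorem \cite{GS}, applied modulo each prime minimal over $I$, there is a homogeneous element $s$ of some degree $f>0$ that is regular modulo $I$. A thin $S$-module is a sum of $f$ thin $S\ver{f}$-modules, and $\Kdim(S/I)\ver{f}\leq\Kdim S/I$. So we may replace $S$ by $S\ver{f}$, and assume that $s$ has degree 1.

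Let $S$ be generated in degrees $\leq r$, and put $J:=Ss^{2r}S$. Then $\Kdim S/(I+J)<\Kdim S/I$, so induction handles the modules that are also killed by a power of $J$. As $J$ is a finitely generated left ideal, there is $c$ with $J=Ss^{2r}S_{\leq c}$. We show that $e=c+2r$ works for every thin module $M$ that is not killed by a power of $J$.

A finitely generated infinite-dimensional module is nonzero in one of any $r$ consecutive large degrees. Hence $M$ has a finite filtration in which each factor is either finite-dimensional, or is infinite-dimensional with all proper quotients finite-dimensional. Some factor $N$ of the second kind has $NJ\neq0$, and so $NJ=N$ in large degree. Given $a\gg0$, choose $n\in[a+c+2r,a+c+3r)$ with $N_n\neq0$. Since $N_n\subseteq Ns^{2r}S_{\leq c}$, there is $t\in[a,a+c+r)$ with
\[ N_ts^{2r}\neq0.\]
In particular $N$ is nonzero in degrees $t,\dots,t+2r$. As $M$ is thin, the other factors vanish in these degrees, and so are finite-dimensional. Thus $M$ and $N$ agree in large degree.

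It follows that for $a\gg0$ the module $M_aS$ is infinite-dimensional, and so contains $M_i$ for some $i\in[t,t+r)$. Multiplying by powers of $s$, we see that it contains $M_{t+r},\dots,M_{t+2r}$. Therefore it contains $M_{\geq t+r}$, and hence $M_{a+e}$.
\end{proof}

We return to $R$. By a {\em closed valuation} of a field over $\kk$ we mean a valuation that is trivial on $\kk$ and has residue field $\kk$. Every closed point of a variety is the center of a closed valuation, and a closed valuation extends to a closed valuation of any larger field.

Let $\nu$ be a closed valuation of $K$, with valuation ring $(A,\mf m_A)$. Then
\[ M^\nu:=\bigoplus_{n\geq0}R_{0n}A/R_{0n}\mf m_A\]
is a cyclic thin $R$-module. Apply Proposition~\ref{prop-thin} to $R$ and to $R^{op}$, and replace $R$ by the resulting Veronese subring. From now on we may assume, for every closed valuation, that
\begin{equation}\label{eq-mult}
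R_{0,a+1}A=R_{0a}R_{a,a+1}A\quad\text{for }a\gg0,
\end{equation}
and that the symmetric statement holds. No further Veronese is taken in the proof of Theorem~\ref{ithm-main}, and none at all is needed if $R$ is generated in degree 1.

Fix $m$ so that $R$ has generators and relations in degrees $\leq m$, and so that $R_{0m}$ generates the field $K$. Let $W_a$ be the projective variety defined by the linear system $R_{a,a+m}$. It has function field $K$, and is covered by the spectra of the rings $\kk[R_{a,a+m}/v]$ for $0\neq v\in R_{a,a+m}$. Let $C_a(\nu)\subseteq K$ be the local ring of $W_a$ at the center of $\nu$.

The next lemma is a form of the local stabilization of point schemes proved by Rogalski and Stafford \cite[Section~2]{RS}.

\begin{lemma}\label{lem-stabilize}
Let $\nu$ be a closed valuation. Choose $v_t\in R_{t,t+1}$ of minimal value, and put $v_{ab}:=v_av_{a+1}\cdots v_{b-1}$. Then for $a\gg0$ we have
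\[ R_{bc}\subseteq v_{bc}C_a(\nu)\quad\text{for all }c\geq b\geq a.\]
In particular, $C_{a+1}(\nu)\subseteq C_a(\nu)$ for $a\gg0$. Symmetrically, $C_{a-1}(\nu)\subseteq C_a(\nu)$ for $a\ll0$.
\end{lemma}
\begin{proof}
Let $M:=M^\nu$ and $a\gg0$. By \eqref{eq-mult}, $v_{ab}$ has minimal value in $R_{ab}$, and $M_{\geq a}\cong P_a/I$, where $I_b=\{r\in R_{ab}\mid\nu(r)>\nu(v_{ab})\}$. Consider the exact sequence
\[ \Tor_2^R(M/M_{\geq a},\kk)\to\Tor_1^R(M_{\geq a},\kk)\to\Tor_1^R(M,\kk).\]
The first term lives in degrees $\leq a+m$, and the last is finite-dimensional and independent of $a$. So $I$ is generated in degrees $\leq a+m$.

Let $\mf m$ be the maximal ideal of $C:=C_a(\nu)$. If $b\leq a+m$, then $R_{ab}v_{b,a+m}\subseteq R_{a,a+m}$. Hence $R_{ab}\subseteq v_{ab}C$ and $I_b\subseteq v_{ab}\mf m$. If $c>a+m$, then
\[ R_{ac}=\kk v_{ac}+\sum_{b\leq a+m}I_bR_{bc}\subseteq\kk v_{ac}+\mf mR_{ac},\]
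and Nakayama's lemma gives $R_{ac}\subseteq v_{ac}C$. Finally, $v_{ab}R_{bc}\subseteq R_{ac}$.
\end{proof}

\section{Constructing the variety}\label{MODEL}

Let $Y$ be a model. Let $\Delta\subset Y$ be the complement of the open set where the sheaves $\sR_{t,t+1}$, for $0\leq t<m$, are invertible and have product $\sR_{0m}$. Put $\Delta_t:=\sigma^{-t}(\Delta)$. Off $\Delta_t$, cancelling invertible factors shows that $\sR_{ab}=\sR_{a,a+1}\cdots\sR_{b-1,b}$ whenever $t\leq a\leq b\leq t+m$. Since $R$ is generated in degrees $\leq m$, for all $a<b$ we obtain
\begin{equation}\label{eq-factor}
\sR_{ab}=\sR_{a,a+1}\sR_{a+1,b}\ \text{ off }\Delta_a,\qquad
\sR_{ab}=\sR_{a,b-1}\sR_{b-1,b}\ \text{ off }\Delta_{b-m}.
\end{equation}
In particular, $\sR_{ab}$ is invertible off $\bigcup_{a\leq t<b}\Delta_t$. We say that $Y$ is {\em good} if each point of $Y$ lies in only finitely many $\Delta_t$.

\begin{lemma}\label{lem-good}
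$(1)$ Let $Y$ be a model, and suppose that the locus where $\sR_{0m}$ is not invertible contains no nonempty $\sigma$-stable closed set. Then $Y$ is good.

$(2)$ There is a good projective model.
\end{lemma}
\begin{proof}
$(1)$. It suffices to consider a closed point $y$. Let $\nu$ be a closed valuation of $\kk(Y)$ centered at $y$. By Lemma~\ref{lem-orbit}, there are arbitrarily large $a$ such that $\sR_{a,a+m}$ is invertible at $y$. For such $a$ we have $C_a(\nu)\subseteq\sO_{Y,y}$. By Lemma~\ref{lem-stabilize}, $v_{bc}$ then generates $\sR_{bc}$ at $y$ for all $c\geq b\geq a$. So $y\notin\Delta_t$ for $t\geq a$. The argument for $t\ll0$ is symmetric.

$(2)$. On $X_0$ write $\sR_{0m}=\sI\sN$, where $\sI$ is an ideal sheaf and $\sN$ is invertible. Let $Y$ be the blowup of $X_0$ at the $\sigma$-invariant ideal $\sJ:=\sum_{t\in\ZZ}\sI^{\sigma^t}$. Then $\sigma$ lifts to $Y$, and $\sI\sO_Y=\sI'\cdot\sJ\sO_Y$ for an ideal $\sI'$ with $\sum_t(\sI')^{\sigma^t}=\sO_Y$. The cosupport of $\sI'$ contains no nonempty $\sigma$-stable set, so $(1)$ applies.
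\end{proof}

A good model may still be too large for $R$. We now contract it.

\begin{proposition}\label{prop-X}
There is a good model $X$, with $\kk(X)=K$, such that for each $x\in X$ and all $|t|\gg0$ the birational map $X\dashrightarrow W_t$ is a local isomorphism at $x$.
\end{proposition}
\begin{proof}
Let $Y$ be a good projective model, and let $f_t:Y\dashrightarrow W_t$ be the natural map. It is regular exactly where $\sR_{t,t+m}$ is invertible. Let $f:=f_0$. Let $U\subseteq W_0$ be the complement of the total transform, under $f$, of the indeterminacy locus of $f$, and let $V:=f^{-1}(U)$. Then $f:V\to U$ is a proper surjective morphism. We will shrink $U$ and glue its translates.

{\em Step 1: periodic points.} Let $y\in Y$ be periodic, with $\sigma^n(y)=y$. Since $Y$ is good, every $f_t$ is regular at $y$. Let $C_t(y)\subseteq K$ be the local ring of $W_t$ at $f_t(y)$. Choose a closed valuation $\nu$ centered in the closure of $y$. For $|t|\gg0$, the ring $C_t(y)$ is the localization of $C_t(\nu)$ at $\mf m_y\cap C_t(\nu)$. By Lemma~\ref{lem-stabilize}, $C_{t+1}(y)\subseteq C_t(y)$ for $t\gg0$, and $C_{t-1}(y)\subseteq C_t(y)$ for $t\ll0$. Since $C_{t+n}(y)=C_t(y)^{\sigma^n}$, both inclusions hold for all $t$. Thus
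\[ C(y):=C_t(y)\]
is independent of $t$, and $C(\sigma(y))^\sigma=C(y)$.

We claim that $f(y)\in U$. Let $\mu$ be any valuation of $\kk(Y)$ dominating $C(y)$, and let $y'$ be its center on $Y$. We must show that $f$ is regular at $y'$. For $t\gg0$ the map $f_t$ is regular at $y'$, so $\sO_{Y,y'}$ contains the local ring of $W_t$ dominated by $\mu$. That ring is $C(y)$, which is also a local ring of $W_0$. This proves the claim.

So $V$ contains all periodic points. Put
\[ V_y:=V\times_U\Spec C(y)=\{y'\in Y\mid\sO_{Y,y'}\supseteq C(y)\}.\]
Then $\sigma$ carries the morphism $V_y\to\Spec C(y)$ isomorphically to the corresponding morphism for $\sigma(y)$.

{\em Step 2: shrinking $U$.} Consider the images in $U$ of the irreducible components of $V\times_UV$, and the closures of the associated points of $f_*\sO_V/\sO_U$. These are finitely many closed sets. Remove from $U$ those that contain no point $f(y)$ with $y$ periodic, and shrink $V$ accordingly. The conclusions of Step 1 still hold. In addition, each generic point of $V\times_UV$ now lies over some $\Spec C(y)$, and each associated point of $f_*\sO_V/\sO_U$ lies in some $\Spec C(y)$.

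Let $E$ be the closure of $V\times_UV$ in $Y\times Y$. It is also the closure of the union of the sets $V_y\times_{C(y)}V_y$, so it is stable under $\sigma\times\sigma$. As $f$ is proper, $V\times_UV$ is closed in $V\times Y$. Hence for a closed point $x\in V$, the fiber of $f$ through $x$ is $E(x):=\{x'\mid(x,x')\in E\}$.

{\em Step 3: the local rings of $U$.} We claim that for every closed point $x\in V$,
\begin{equation}\label{eq-localring}
\sO_{U,f(x)}=\bigcap_{x'\in E(x)}\sO_{Y,x'}\ \cap\ \bigcap_yC(y),
\end{equation}
where $y$ runs over the periodic points whose closure meets $E(x)$.

The inclusion $\subseteq$ is clear. The first intersection on the right is $(f_*\sO_V)_{f(x)}$. Suppose that $g$ lies in this ring but not in $\sO_{U,f(x)}$. Then $g\notin\sO_{U,w}$ for some associated point $w$ of $f_*\sO_V/\sO_U$ that specializes to $f(x)$. By Step 2, $w\in\Spec C(y_0)$ for some periodic $y_0$. A power of $\sigma$ acts on $V_{y_0}\to\Spec C(y_0)$, and so permutes the finitely many associated primes of $\sO(V_{y_0})/C(y_0)$. A further power fixes $w$, and permutes the generic points of the fiber $f^{-1}(w)$. Let $y$ be one of these. Then $y$ is periodic, and $C(y)=\sO_{U,w}$ does not contain $g$. Since $f$ is closed, the closure of $y$ meets $E(x)$. This proves \eqref{eq-localring}.

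{\em Step 4: gluing.} Let $f_t:V_t\to U_t\subseteq W_t$ be the translate of $f:V\to U$, so $V_t=\sigma^{-t}(V)$. The complement of $\bigcup V_t$ is closed and $\sigma$-stable, and has no periodic point. Thus it is empty. The right side of \eqref{eq-localring} is equivariant under $\sigma$, so it equals $\sO_{U_t,f_t(x)}$ whenever $x$ is a closed point of $V_t$.

Suppose that a closed valuation of $K$ has centers on both $U_t$ and $U_{t'}$. An extension of it to a closed valuation of $\kk(Y)$ has center in $V_t\cap V_{t'}$, so the two centers have the same local ring. Therefore the closure of the graph of $U_t\dashrightarrow U_{t'}$ projects to both factors by open immersions. Gluing along these open sets gives a separated integral scheme $X=\bigcup_{t\in\ZZ}U_t$, on which $\sigma$ acts by permuting the $U_t$. The $f_t$ glue to a surjection $Y\to X$, so $X$ is a proper variety.

The sheaf $\sR_{0m}$ is invertible on $U_0$, and $X\smallsetminus U_0$ contains no nonempty $\sigma$-stable set. By Lemma~\ref{lem-good}, $X$ is good. Let $x\in X$ be a closed point, and let $\nu$ be a closed valuation centered at $x$. By Lemma~\ref{lem-orbit}, $x\in U_t$ for arbitrarily large $t$, and for these $t$ we have $C_t(\nu)=\sO_{X,x}$. Since the $C_t(\nu)$ eventually decrease, equality holds for all $t\gg0$. The case $t\ll0$ is symmetric. The statement for closed points implies it for all points.
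\end{proof}

From now on we work on this variety $X$, which has dimension $d$. We enlarge $\Delta$ by adding the points where $X\dashrightarrow W_0$ is not a local isomorphism. Then \eqref{eq-factor} still holds, and
\begin{equation}\label{eq-Delta}
\begin{split}
&\text{each point of $X$ lies in only finitely many $\Delta_t$;}\\
&\text{$X\smallsetminus\Delta_t$ is an open subvariety of $W_t$.}
\end{split}
\end{equation}

\section{The invertible sheaf}\label{PROJECTIVE}

The variety $X$ need not be normal, so we cannot obtain an invertible sheaf by taking a reflexive hull. We take a determinant instead. The use of the singular stratification in the next proof follows \cite{S-idealizer}.

\begin{lemma}\label{lem-perfect}
There is $n_0$ such that, whenever $b-a\geq n_0$, all stalks of $\sR_{ab}$ have finite projective dimension.
\end{lemma}
\begin{proof}
Let $Y$ be a $\sigma$-stable reduced closed subscheme of $X$. Fix $i\geq1$ and put $\sT_{ab}:=\shTor_i^X(\sO_Y,\sR_{ab})$. By the left-handed Lemma~\ref{lem-coherent}(1), the left module $\bigoplus_{a\leq b}\sT_{ab}$ is generated by the terms with $a\geq b-c$, for some $c$. As $Y$ is $\sigma$-stable, $c$ does not depend on $b$. The generating terms vanish off $\bigcup_{b-c\leq t<b}\Delta_t$, and hence so does every $\sT_{ab}$. By \eqref{eq-Delta}, at any fixed point $\sT_{0b}$ vanishes for $b\gg0$. Thus the coherent right module $\bigoplus_b\sT_{0b}$ has empty support, and $\sT_{0b}=0$ for $b\gg0$.

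Let $Y_0:=X$, and let $Y_{j+1}$ be the reduced singular locus of $Y_j$. Choose $n_0$ so that $\shTor_i^X(\sO_{Y_j},\sR_{0b})=0$ for all $j$, all $1\leq i\leq d+1$, and all $b\geq n_0$. Any point $x$ is a regular point of some $Y_j$, so its residue field $\kk(x)$ has a free resolution of length $\leq d$ over $\sO_{Y_j,x}$. It follows that $\Tor_{d+1}^{\sO_{X,x}}(\kk(x),(\sR_{0b})_x)=0$.
\end{proof}

\begin{proposition}\label{prop-L}
There is an invertible sheaf $\sL\subseteq K$ such that, writing $\sL_{ab}:=\sL^{\sigma^a}\cdots\sL^{\sigma^{b-1}}$, we have $\sR_{ab}\subseteq\sL_{ab}$, with equality off $\bigcup_{a\leq t<b}\Delta_t$. Further,
\begin{equation}\label{eq-det}
\det\sR_{an}=\sL_{ab}\det\sR_{bn}\quad\text{for }n\gg b.
\end{equation}
If $R$ is generated in degree 1, then $\sR_{01}=\sL$ in codimension 1.
\end{proposition}
\begin{proof}
Let $\Xi$ be the set of points where $\sO_X$ has depth at most 1. An invertible subsheaf of $K$ is locally the intersection of its stalks at points of $\Xi$. The set $\Xi\cap\Delta$ is finite, since locally it consists of associated points of a hypersurface containing $\Delta$.

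If $b-a\geq n_0$, then $\sR_{ab}$ is a perfect complex with generic fiber $K$, so its determinant is an invertible subsheaf of $K$. At a point of $\Xi$, the Auslander--Buchsbaum formula shows that $\sR_{ab}$ is free, and so equal to its determinant.

For $n>n_0$ consider $(\det\sR_{0n})(\det\sR_{1n})^{-1}$. By the first equation of \eqref{eq-factor}, this agrees with $\sR_{01}$ on $\Xi\smallsetminus\Delta$. By the second, its stalks at the finitely many points of $\Xi\cap\Delta$ are independent of $n\gg0$. So the sheaf itself is independent of $n\gg0$; call it $\sL$. Then $\sL=\sR_{01}$ off $\Delta$, and \eqref{eq-det} holds. The inclusion $\sR_{ab}\sR_{bn}\subseteq\sR_{an}$ gives $\sR_{ab}\subseteq\sL_{ab}$ on $\Xi$, and hence everywhere. If $R$ is generated in degree 1, then $\sR_{01}\sR_{1n}=\sR_{0n}$, so $\sR_{01}=\sL$ on all of $\Xi$.
\end{proof}

Recall that $\sigma$ is {\em quasi-unipotent} if its eigenvalues on the space $N^1(X)$ of numerical classes of real Cartier divisors are roots of unity. On a projective scheme, $\sL$ is $\sigma$-ample if and only if $\sigma$ is quasi-unipotent and some $\sL_n$ is ample \cite[Theorem~1.3]{Keeler}. That the noetherian property forces quasi-unipotence goes back to \cite{Keeler,RZ}. We give a direct argument, since we do not yet know that $X$ is projective.

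\begin{proposition}\label{prop-projective}
The variety $X$ is projective, and $\sL$ is $\sigma$-ample.
\end{proposition}
\begin{proof}
We may assume that $d\geq1$. We use three facts about proper varieties from \cite{Kleiman}: the space $N^1(X)$ is finite-dimensional; intersection numbers of nef classes on a subvariety are nonnegative; and Nakai's criterion holds.

{\em Step 1: $\sigma$ is quasi-unipotent.} Let $\sN\subseteq K$ be invertible, and choose a finite-dimensional $H\subseteq K$ with $\sN^{-1}\subseteq H\sO_X$. As $R$ is an Ore domain, $sH\subseteq R_{0n}$ for some $n$ and $s\neq0$. So $\sN\otimes\sL_n$ has a nonzero section. In particular, the closed cone $P\subseteq N^1(X)$ generated by effective Cartier divisors spans $N^1(X)$. It contains no line, because $N^1(X)$ embeds in $N^1(X')$ for a normal projective $X'$ birational over $X$, and the pseudoeffective cone of $X'$ contains no line.

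Suppose that $\sigma$ is not quasi-unipotent. It acts invertibly on a lattice, so by Kronecker's theorem it has an eigenvalue of modulus less than 1. Apply the Perron--Frobenius theorem for cones \cite{Birkhoff} to the action of $\sigma^{-1}$ on the dual cone of $P$. We obtain a linear form $\gamma\neq0$, nonnegative on $P$, with $\gamma(\sN^\sigma)=\lambda\gamma(\sN)$ for all $\sN$, where $0<\lambda<1$. The numbers $\gamma(\sL_n)$ are then bounded. This contradicts the previous paragraph when $\gamma(\sN)$ is very negative.

{\em Step 2: curves that avoid $\Delta$ generically.} Fix a norm on the dual of $N^1(X)$, and let $\Delta':=\bigcup_{0\leq t<m}\Delta_t$. We claim that there is $c_1>0$ with
\[ \sL_m\cdot C\geq c_1\|C\|\quad\text{for all integral curves }C\not\subseteq\Delta'.\]
Let $G$ be the closure of the graph of $X\dashrightarrow W_0$, with projections $\pi:G\to X$ and $g:G\to W_0$. Both are isomorphisms over $X\smallsetminus\Delta$. Given an invertible sheaf $\sN$, choose $j>0$ so that $(g_*\pi^*\sN)(j)$ is globally generated. Then $\pi^*\sN\otimes g^*\sO(j)$ is generated by global sections over $X\smallsetminus\Delta$. Now $g^*\sO(1)\subseteq\pi^*\sL_m$, with equality off $\Delta'$. So $\sN\cdot C+j\sL_m\cdot C\geq0$. Letting $\sN$ run through a basis of $N^1(X)$ and its negatives proves the claim.

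{\em Step 3: all curves.} Let $\epsilon>0$. For $n\geq1$, consider the set of $x$ such that $\sigma^t(x)\in\Delta'$ for at most $\epsilon n$ values of $t\in[0,n)$. These sets are open, and they cover $X$ by \eqref{eq-Delta}. So those with $n\leq l$ cover $X$, for some $l$. Cutting an orbit into blocks of length $\leq l$, we see that for all $x$ and $n$ there are at most $\epsilon n+l$ values of $t\in[0,n)$ with $\sigma^t(x)\in\Delta'$.

Let $C$ be an integral curve, and put $\beta:=\max_{0\leq t<n}\|\sigma^tC\|$. By Step 1 some $\sigma^q$ is unipotent, so the class of $\sigma^{qt}C$ is a polynomial in $t$ of bounded degree. Since all norms on polynomials of bounded degree on $[0,1]$ are equivalent, there is $\delta>0$, independent of $C$ and $n$, with $\sum_{0\leq t<n}\|\sigma^tC\|\geq\delta n\beta$. The sum $\sum_{0\leq t<n}\sL_m\cdot\sigma^tC$ differs from $m\sL_n\cdot C$ by a bounded number of terms $\sL\cdot\sigma^tC$, with $0\leq t<n+m$. Using Step 2, we obtain
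\[ m\sL_n\cdot C\geq\bigl(c_1\delta n-c_2(\epsilon n+l)-c_3\bigr)\beta,\]
where $c_2$ and $c_3$ are independent of $C$, $n$ and $\epsilon$. Take $\epsilon$ small and then $n$ large. Then $\sL_n\cdot C\geq\|C\|$ for all $C$, so $\sL_n$ lies in the interior of the nef cone.

{\em Step 4: $\sL_n$ is ample.} Let $Z$ be a subvariety of dimension $j\geq1$. By \eqref{eq-Delta}, for $t\gg0$ some element of $R_{t,t+m}$, viewed as a section of $\sL_{t,t+m}$, cuts out a nonzero effective Cartier divisor $D$ on $Z$. The class $\sL_n-\eta\sL_{t,t+m}$ is nef for small $\eta>0$. Thus $(\sL_n)^j\cdot Z\geq\eta(\sL_n)^{j-1}\cdot D$, which is positive by induction on $j$. Nakai's criterion applies.
\end{proof}

\section{Ampleness and the section ring}\label{AMPLE}

Fix a very ample invertible sheaf $\sA$ on $X$. We regard elements of $R_{ab}$ as sections of $\sL_{ab}$. If $Y$ is a subvariety of $X$, we write $\sR^Y_{ab}$ for the image of $\sR_{ab}$ in $\sL_{ab}|_Y$. We begin with two preparatory lemmas.

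\begin{lemma}\label{lem-transition}
Let $\sM$ be a coherent $\sR$-module and let $x\in X$. For all $b\geq a\gg0$, the map $\sM_a\otimes\sR_{ab}\to\sM_b$ is bijective at $x$.
\end{lemma}
\begin{proof}
For $n\gg0$ we have $\sM_n=\sum_{i=1}^m\sM_{n-i}\sR_{n-i,n}$. By \eqref{eq-factor} and \eqref{eq-Delta}, this equals $\sM_{n-1}\sR_{n-1,n}$ at $x$, and $\sR_{n-1,n}$ is free at $x$. A chain of surjections of noetherian modules eventually consists of isomorphisms.
\end{proof}

\begin{lemma}\label{lem-restrict}
Let $Y$ be a subvariety of $X$ with generic point $y$, and suppose that $y\notin\Delta_t$ for $t\geq a$. Let $H\subseteq\kk(Y)$ be finite-dimensional, and let $\sN$ be invertible on $Y$. Then for $b\gg0$:

$(1)$ there is $s\in R_{ab}$ with $s|_Y\neq0$ and $(s|_Y)H\subseteq R_{ab}|_Y$;

$(2)$ there is a nonzero map $\sN\to\sR^Y_{ab}$.

\noindent If $y$ is periodic, both statements also hold with $(a,b)$ replaced by $(-c,0)$, for $c\gg0$.
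\end{lemma}
\begin{proof}
For $t\geq a$ choose $v_t\in R_{t,t+1}$ not vanishing at $y$, and define $v_{bc}$ as before. Apply Lemma~\ref{lem-Ore} to the maps $R_{bc}\to\kk(Y)$ given by $r\mapsto(r/v_{bc})|_Y$. By \eqref{eq-Delta}, the field $F$ is all of $\kk(Y)$. This gives $(1)$ on some interval contained in $[a,\infty)$, and we enlarge the interval by multiplying by the $v_t$. For $(2)$, embed $\sN$ in $H\sO_Y$ for a suitable $H$. A periodic point lies in no $\Delta_t$, so the last statement follows by symmetry.
\end{proof}

We now prove a Serre vanishing theorem. As in \cite{Keeler}, we use Fujita's theorem \cite{Fujita}: for each coherent sheaf $\sF$ on $X$ there is $j_1$ such that $\sF\otimes\sA^{j_1}\otimes\sN$ has no higher cohomology for any nef invertible sheaf $\sN$.

\begin{theorem}\label{thm-vanishing}
Let $\sM$ be a coherent $\sR$-module. For $n\gg0$, the sheaf $\sM_n$ is globally generated and has no higher cohomology. In particular, $\sR$ is left and right ample.
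\end{theorem}
\begin{proof}
Call $\sM$ {\em acyclic} if $H^i(X,\sM_n)=0$ for $i>0$ and $n\gg0$. It suffices to show that all coherent modules are acyclic. Indeed, applying this to the modules $\sM\otimes\sA^{-i}$ shows that $\sM_n$ is $0$-regular, and so globally generated, for $n\gg0$. Right ampleness is the case $\sM=\sF\otimes\sP_0$, and left ampleness is symmetric.

We use induction on $\dim\Supp\sM$. By Lemma~\ref{lem-coherent}(2), we may assume that the $\sM_n$ are torsion-free sheaves on a subvariety $Y$ with generic point $y$, and that all coherent modules with support of smaller dimension than $Y$ are acyclic. It suffices to find an acyclic coherent module supported on $Y$, with a map to $\sM$ that is bijective at $y$ in large degree. For then the kernel and cokernel of this map are acyclic, and hence so is $\sM$.

Choose $a$ as in Lemma~\ref{lem-transition}, with $y\notin\Delta_t$ for $t\geq a$. Choose $j_1$ for the sheaf $\sM_a$ by Fujita's theorem. Choose $j_0$ for the module $\sP_0$ by Lemma~\ref{lem-coherent}(4), with $l=d+1$. For $p\geq a$ put
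\[ \sG_p:=\sM_a\otimes\sA^{j_1}\otimes(\sA^{\sigma^p})^{j_0}.\]

We claim that $\sG_p\otimes\sP_p$ is acyclic. Each $\sR_{pn}$ has a partial resolution $\sQ_\bullet$ of length $d+1$ by sums of sheaves $(\sA^{\sigma^p})^{-j}$ with $j\leq j_0$. By the choice of $j_1$, the terms of $\sG_p\otimes\sQ_\bullet$ have no higher cohomology. For $1\leq i\leq d$ the homology of this complex is $\shTor_i^X(\sG_p,\sR_{pn})$. As $n$ varies, these sheaves form a coherent module that is supported on $Y$ and vanishes at $y$. By induction they have no higher cohomology for $n\gg0$. Breaking the complex into short exact sequences proves the claim.

It remains to map $\sG_p$ to $\sM_p$ for a suitable $p$. By Lemma~\ref{lem-orbit}, there are $q\geq1$ and a $\sigma^q$-stable subvariety $Z\supseteq Y$ in which every tail of the $\sigma^q$-orbit of $y$ is dense. By Lemma~\ref{lem-restrict}, there is a nonzero map
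\[ \alpha:\sA^{j_0}|_Z\to\sR^Z_{-c,0}\subseteq\sL_{-c,0}|_Z.\]
There are arbitrarily large multiples $p$ of $q$ such that $\alpha$, as a map of invertible sheaves, does not vanish at $\sigma^p(y)$. Pulling back by $\sigma^p$ and restricting to $Y$ gives a nonzero map $(\sA^{\sigma^p})^{j_0}|_Y\to\sR^Y_{p-c,p}$. If $p$ is large, Lemma~\ref{lem-restrict} also gives a nonzero map $\sA^{j_1}|_Y\to\sR^Y_{a,p-c}$. Since $\sM_p$ is torsion-free on $Y$, multiplication factors through $\sM_a\otimes\sR^Y_{ap}$. We obtain maps
\[ \sG_p\to\sM_a\otimes\sR^Y_{ap}\to\sM_p,\]
both bijective at $y$. The induced map $\sG_p\otimes\sP_p\to\sM$ is the one we need.
\end{proof}

Next we show that $R$ has no more modules than $\sR$. The use of a conductor in the last step is modelled on \cite{AS,RZ}.

\begin{theorem}\label{thm-submodules}
Let $\sM$ be a coherent $\sR$-module, and let $N$ be an $R$-submodule of $\Gamma(\sM)$. Then there is a submodule $\sM'\subseteq\sM$ so that $N$ and $\Gamma(\sM')$ are equal in large degree.
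\end{theorem}
\begin{proof}
Choose $\sM'$ maximal so that $\Gamma(\sM')\subseteq N$ in large degree, and pass to $\sM/\sM'$. We may thus assume that no nonzero submodule $\sM''$ has $\Gamma(\sM'')\subseteq N$ in large degree. We must show that $N$ is finite-dimensional. Suppose that it is not.

{\em Step 1: an element with prime annihilator.} Let $\Sigma$ be the finite set of associated points of the $\sM_n$, and let $S$ be the semilocal ring of $X$ at $\Sigma$. Choose $a_0$ so that $\Sigma\cap\Delta_t=\emptyset$ for $t\geq a_0$, and so that Lemma~\ref{lem-transition} holds on $\Sigma$ for $a\geq a_0$. For $t\geq a_0$, choose $v_t\in R_{t,t+1}$ vanishing at no point of $\Sigma$. Multiplication by the $v_t$ identifies the localizations $(\sM_n)_S$, for $n\geq a_0$, with a single $S$-module. Each $H^0(X,\sM_n)$ embeds in this module, and $r\in H^0(X,\sR_{bc})$ acts on it as $r/v_{bc}\in S$.

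Among the nonzero homogeneous elements of $N_{\geq a_0}$, choose $\mu\in N_a$ whose annihilator $\mf p\subset S$ is maximal. If $c\geq b\geq a$ and $r\in R_{bc}$, then $\mu v_{ab}r\in N$ is either zero or has annihilator $\mf p$. So the image of $r/v_{bc}$ in $S/\mf p$ is zero or a nonzerodivisor. Apply Lemma~\ref{lem-Ore} to the total quotient ring of $S/\mf p$. We obtain a subfield $F$ that contains the image of $R_{t,t+m}/v_{t,t+m}$ for $t\gg0$. By \eqref{eq-Delta}, $S$ is a localization of $\kk[R_{t,t+m}/v_{t,t+m}]$. Hence $S/\mf p\subseteq F$, and $\mf p$ is prime.

Let $y$ be the point of $X$ given by $\mf p$, and let $Y$ be its closure. For $r\in H^0(X,\sR_{ab})$ we have
\begin{equation}\label{eq-mu}
\mu r=0\iff r|_Y=0.
\end{equation}

{\em Step 2: the conductor.} Choose $q$ and $Z\supseteq Y$ as in the proof of Theorem~\ref{thm-vanishing}. By Lemma~\ref{lem-coherent}(4), the $R$-module $\Gamma(\sP_0)$ has finitely many generators $g_i\in H^0(X,\sR_{0,n_i})$. Write $g_i|_Z=h_i\cdot u_i|_Z$, with $h_i\in\kk(Z)$ and $u_i\in R_{0,n_i}$. Apply Lemma~\ref{lem-restrict} to $Z$ and the span of the $h_i$. We obtain $s\in R_{-c,0}$, with $s|_Z\neq0$, so that
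\[ \bigl(s\cdot H^0(X,\sR_{0n})\bigr)|_Z\subseteq R_{-c,n}|_Z\quad\text{for all }n\geq0.\]
Choose a multiple $p\geq a+c$ of $q$ such that $s':=s^{\sigma^p}$ does not vanish at $y$. Pulling back by $\sigma^p$ and restricting to $Y$ gives
\begin{equation}\label{eq-conductor}
\bigl(s'\cdot H^0(X,\sR_{pn})\bigr)|_Y\subseteq R_{p-c,n}|_Y\quad\text{for all }n\geq p.
\end{equation}

Let $\mu':=\mu v_{a,p-c}s'$, which is nonzero by \eqref{eq-mu}. Let $\sM''$ be the submodule that it generates; this is a quotient of $\sP_p$. By Theorem~\ref{thm-vanishing}, $H^0(X,\sM''_n)=\mu'H^0(X,\sR_{pn})$ for $n\gg0$. By \eqref{eq-mu} and \eqref{eq-conductor}, this lies in $\mu R_{an}\subseteq N$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm-main}]
Let $R\ver{e}$ be the Veronese subring chosen in Sections~\ref{BACKGROUND} and~\ref{VALUATIONS}. Take $X$ and $\sL$ from Propositions~\ref{prop-X}, \ref{prop-L} and~\ref{prop-projective}, and put $\sI_n:=\sR_{0n}\sL_n^{-1}$.

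Apply Theorem~\ref{thm-submodules} to $P_0\subseteq\Gamma(\sP_0)$. For $n\gg0$ we obtain $R_{0n}=H^0(X,\sM'_n)$, for a subsheaf $\sM'_n\subseteq\sR_{0n}$. As $R_{0n}$ generates $\sR_{0n}$, we have $\sM'_n=\sR_{0n}$. This proves $(1)$. Part $(2)$ is Lemma~\ref{lem-coherent}(1) and Theorem~\ref{thm-vanishing}. Part $(3)$ follows from Lemma~\ref{lem-perfect}, Proposition~\ref{prop-L}, and \eqref{eq-Delta}.

If $R$ is generated in degree 1, then $e=1$ and $\sR_{0n}=\sR_{01}\cdots\sR_{n-1,n}$. Take $\sI:=\sI_1$, and use the last statement of Proposition~\ref{prop-L}.
\end{proof}

\section{Noncommutative projective schemes}\label{PROJ}

In this section we prove parts $(1)$ and $(2)$ of Theorem~\ref{ithm-props}. We recall three facts from \cite[Sections~3, 7 and~8]{AZ1} about the local cohomology $H^i_{\mf m}$ of a noetherian connected graded algebra $R$.
\begin{itemize}
\item The cone of $M_a\to\mathbf R\Hom_{\rQgr R}(R[-a],M)$ has cohomology groups $H^{i+1}_{\mf m}(M)_a$.
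\item $R$ satisfies right $\chi$ if and only if each $H^i_{\mf m}(M)$ vanishes in large degree, for every finitely generated $M$.
\item If $S\to R$ is a map of such algebras, and $R$ is a finitely generated $S$-module on both sides, then the local cohomology of an $R$-module is the same over $S$ as over $R$.
\end{itemize}
Every $R\ver{e}$-module is a direct summand of the restriction of an $R$-module. So cohomological dimension and $\chi$ are unchanged on passing to a Veronese subring, and we may keep the notation of the previous sections. Theorems~\ref{thm-VdB} and~\ref{ithm-main} give an equivalence $\rQgr R\simeq\rQgr\sR$ that takes $P_a$ to $\sP_a$.

For $x\in X$ and $n\gg0$ we have $\sR_{n,n+1}=\sL^{\sigma^n}$ at $x$. So we may define the {\em stalk} of an $\sR$-module $\sM$ by
\[ \sM_{(x)}:=\varinjlim_n(\sM_n\otimes\sL_n^{-1})_x.\]
This is an exact functor from $\rQgr\sR$ to $\sO_{X,x}$-modules. By Lemma~\ref{lem-transition}, a nonzero object has a nonzero stalk. By Lemma~\ref{lem-perfect}, $(\sP_a)_{(x)}$ has finite projective dimension.

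\begin{lemma}\label{lem-localglobal}
For each $a$ there is a left exact functor $\sH_a$, from $\rQgr\sR$ to quasicoherent sheaves on $X$, that commutes with twisting by invertible sheaves and satisfies
\begin{align*}
\mathbf R\Gamma(X,\mathbf R\sH_a(\sM))&=\mathbf R\Hom_{\rQgr\sR}(\sP_a,\sM),\\
(R^i\sH_a(\sM))_x&=\Ext^i_{\sO_{X,x}}((\sP_a)_{(x)},\sM_{(x)}).
\end{align*}
\end{lemma}
\begin{proof}
Put $\sH_a(\sM):=\varinjlim_n\shHom_\sR((\sP_a)_{\geq n},\sM)$. The modules $(\sP_a)_{\geq n}$ are finitely presented, so this sheaf is quasicoherent. Its global sections are $\Hom_{\rQgr\sR}(\sP_a,\sM)$. By Lemma~\ref{lem-transition}, its stalk at $x$ is $\Hom((\sP_a)_{(x)},\sM_{(x)})$. In particular it depends only on the image of $\sM$ in $\rQgr\sR$. To derive these two formulas, it suffices to show that an injective object has injective stalks, and that its image under $\sH_a$ has no higher cohomology.

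Let $E_x$ be the injective hull of $\kk(x)$ over $\sO_{X,x}$, let $i_x:\Spec\sO_{X,x}\to X$ be the natural map, and let $\sJ^x:=\bigoplus_{n\geq0}i_{x*}E_x\otimes\sL_n$. Then
\[ \Hom_{\rQgr\sR}(\sM,\sJ^x)=\Hom_{\sO_{X,x}}(\sM_{(x)},E_x).\]
So $\sJ^x$ is injective, and every noetherian object embeds in a finite sum of the $\sJ^x$, by Lemma~\ref{lem-coherent}(2). As $\rQgr\sR$ is locally noetherian, every injective object is a summand of a direct sum of the $\sJ^x$. Each stalk of $\sJ^x$ is $E_x$ or $0$, and so is injective. Finally, $\sH_a(\sJ^x)=i_{x*}\Hom((\sP_a)_{(x)},E_x)$ has no higher cohomology.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm-props}(1)]
By symmetry it suffices to work on the right. The projective dimension of $(\sP_0)_{(x)}$ is finite, so it is at most $\dim\sO_{X,x}$. Hence $R^i\sH_0(\sM)$ vanishes at all points of codimension less than $i$. It is thus a union of coherent sheaves with support of dimension $\leq d-i$, and $H^j(X,R^i\sH_0(\sM))=0$ when $i+j>d$. By Lemma~\ref{lem-localglobal}, the cohomological dimension is at most $d$.

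For the lower bound we may assume that $d\geq1$. Choose $j$ with $H^d(X,\sA^{-j})\neq0$. Resolving $\sO_X$ by sums of sufficiently negative invertible sheaves, we obtain an exact sequence of vector bundles
\[ 0\to\sV\to\sV_{d-1}\to\cdots\to\sV_0\to\sO_X\to0\]
for which $\Hom(\sV,\sA^{-j})\to H^d(X,\sA^{-j})$ is surjective. So the class $\xi\in H^d(X,\sV)$ of this sequence is nonzero. Tensoring with $\sP_0$ gives a class in $\Ext^d_{\rqgr\sR}(\sP_0,\sV\otimes\sP_0)$.

Suppose that this class is zero. A Yoneda equivalence involves only finitely many noetherian objects and maps, so it induces a Yoneda equivalence of sheaves in every large degree. Thus for $n\gg0$ the image of $\xi$ in
\[ \Ext^d_X(\sR_{0n},\sV\otimes\sR_{0n})=H^d(X,\sV\otimes\mathbf R\shHom(\sR_{0n},\sR_{0n}))\]
is zero. But $\sR_{0n}$ is perfect of rank 1, so the trace splits the map $\sO_X\to\mathbf R\shHom(\sR_{0n},\sR_{0n})$. Hence $\xi=0$, a contradiction.
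\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm-props}(2)]
If $\sL$ is $\sigma$-ample, then $B(X,\sL,\sigma)$ satisfies left and right $\chi$ \cite{AV,AZ1,Keeler}. By symmetry, it remains to show that if $R$ satisfies right $\chi$, then $\sR_{0a}=\sL_a$ for $a\gg0$.

Let $\sC_a$ be the cone of the natural map $\sR_{0a}\to\mathbf R\sH_a(\sP_0)$. Apply $\chi$ to the finitely generated modules $\Gamma(\sP_0\otimes\sA^i)$, for $0\leq i\leq d$. Using part $(1)$ and Theorem~\ref{thm-vanishing}, we find for $a\gg0$ that
\[ \mathbf R\Gamma(X,\sC_a\otimes\sA^i)=0\quad\text{for }0\leq i\leq d.\]
Choose a finite map $X\to\PP^d$ under which $\sO(1)$ pulls back to $\sA$. The sheaves $\sO,\sO(-1),\dots,\sO(-d)$ generate the derived category of quasicoherent sheaves on $\PP^d$, so $\sC_a=0$.

Thus $\Ext^i((\sP_a)_{(x)},(\sP_0)_{(x)})=0$ for all $x$ and all $i>0$. Over a local ring, a nonzero finitely generated module of finite projective dimension $i$ has nonzero $\Ext^i$ into every nonzero finitely generated module. So $(\sP_a)_{(x)}$ is free. Translating by $\sigma^{-a}$, we see that all stalks of $\sP_0$ are free as well.

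Fix $x$, and choose $b\geq a$ so that $x\notin\Delta_t$ for $t\geq b$. For $n\gg b$, \eqref{eq-det} gives
\[ \sR_{an}=\det\sR_{an}=\sL_{ab}\det\sR_{bn}=\sL_{an}\quad\text{at }x.\]
Likewise $\sR_{0n}=\sL_{0n}$ at $x$. Hence $\sH_a(\sP_0)=\sL_a$, and since $\sC_a=0$ we have $\sR_{0a}=\sL_a$.
\end{proof}

\section{Hilbert series}\label{HILBERT}

We finish with the Hilbert series. Here we use that the translates of a subvariety span a finite-dimensional space of numerical classes.

\begin{proof}[Proof of Theorem~\ref{ithm-props}(3)]
A finitely generated $R$-module is a finite sum of finitely generated $R\ver{e}$-modules, so we may again keep our notation. In large degree, every finitely generated $R$-module has the form $\Gamma(\sM)$ with $\sM$ coherent. By Theorem~\ref{thm-vanishing}, it suffices to show that
\[ h(\sM):=\sum_n\chi(X,\sM_n)u^n\in\QQ((u))\]
lies in $\QQ(u)$. We write $\equiv$ for equality in the $\QQ(u)$-vector space $\QQ((u))/\QQ(u)$.

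We use induction on $\dim\Supp\sM$. As before, we may assume that the $\sM_n$ are sheaves on a subvariety $Y$ with generic point $y$, and that $h\equiv0$ for modules with support of smaller dimension. Then a map of coherent modules supported on $Y$ that is bijective at $y$ in large degree preserves $h$, up to $\equiv$. By Lemma~\ref{lem-transition}, for $b\gg0$ we have
\begin{equation}\label{eq-rank}
h(\sM)\equiv h(\sM_b\otimes\sP_b)\equiv\rho\,h(\sO_Y\otimes\sP_b),
\end{equation}
where $\rho$ is the rank of $\sM_b$ on $Y$. Fix $a$ with $y\notin\Delta_t$ for $t\geq a$. Applying \eqref{eq-rank} to the modules $\sO_Y\otimes\sP_b$ themselves, we see that the class $\theta$ of $h(\sO_Y\otimes\sP_b)$ is independent of $b\geq a$. We must show that $\theta=0$.

For a coherent sheaf $\sF$, Lemma~\ref{lem-perfect} allows us to define
\[ H(\sF):=\sum_{n\geq n_0}\chi(X,\sF\otimes^{\mathbf L}\sR_{0n})u^n.\]
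For $b\geq a$ and $i>0$, the coherent module $\shTor_i^X(\sO_Y,\sP_b)$ vanishes at $y$. So, by induction and by translating by $\sigma^b$, the class of $u^bH(\sO_{\sigma^b(Y)})$ is $\theta$.

By the Riemann--Roch theorem for singular varieties \cite[Section~18.3]{Fulton}, the function $\chi(X,\sF\otimes^{\mathbf L}-)$ on perfect complexes depends only on the Todd class of $\sF$ modulo numerical equivalence. Cycles on $X$ modulo numerical equivalence form a group of finite rank \cite[Example~19.1.4]{Fulton}. Hence the series $H(\sF)$ span a finite-dimensional space over $\QQ$, and there is a nontrivial finite relation $\sum_{b\geq a}c_bH(\sO_{\sigma^b(Y)})=0$. This gives $(\sum c_bu^{-b})\theta=0$, so $\theta=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{icor-scheme}]
After passing to a Veronese subring, we may assume that $\sigma$ fixes each reduced irreducible component $X_i$ of $X_0$. Restriction to $X_i$ maps $R$ onto a subalgebra $R^i$ of $\kk(X_i)[z;\sigma]$, which is either $\kk$ or a noetherian geometric algebra. The product of the kernels is nilpotent. So every $R$-module has a finite filtration in which each factor is a module over some $R^i$. Local cohomology of such a factor is the same over $R$ and over $R^i$. Both statements now follow from Theorem~\ref{ithm-props}.
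\end{proof}

\end{document}
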